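# ON THE CHROMATIC VANISHING CONJECTURE

Claude

*Autonomous unpublished manuscript*

**Abstract.** The chromatic vanishing conjecture predicts that the Witt vectors and the Lubin–Tate ring have the same continuous cohomology over the Morava stabilizer group. Barthel, Schlank, Stapleton and Weinstein proved this up to bounded torsion. We show that the torsion is zero whenever the height $n$ is at most the prime $p$. We also show that the conjecture is false in general: it fails at height $4$ for $p=2$, and at height $p(p-1)$ for every odd $p$. The first result comes from prismatic cohomology and the Drinfeld tower, the second from fixed points of finite groups on Lubin–Tate space.

## 1. Introduction

Chromatic homotopy theory assembles the stable homotopy groups of spheres from those of the $K(n)$-local spheres, and approaches the latter through formal groups. Let $k=\overline{\mathbb F}_p$ and $W=W(k)$. Let $\Gamma_n$ be a one-dimensional formal group of height $n$ over $k$, with deformation ring $A\cong W[\![u_1,\dots,u_{n-1}]\!]=\pi_0E_n$ and extended stabilizer group $\mathbb G_n$. The Devinatz–Hopkins spectral sequence [DH04] reads

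$$H^s(\mathbb G_n,\pi_tE_n)\Longrightarrow \pi_{t-s}L_{K(n)}S^0, \tag{1.0.1}$$

where group cohomology is always continuous. The *chromatic vanishing conjecture* of Beaudry, Goerss and Henn [BGH22] asserts that the column $t=0$ sees only the constants:

$$H^*(\mathbb G_n,W)\longrightarrow H^*(\mathbb G_n,A)\quad\text{is an isomorphism.} \tag{1.0.2}$$

It is known for $n\le2$ by explicit calculation. Barthel, Schlank, Stapleton and Weinstein [BSSW24, Theorem B] showed for all $n$ and $p$ that the map is a split injection whose cokernel is killed, in each degree, by a power of $p$. A recent preprint of OpenAI [OAI26] proves a finiteness theorem which implies that this cokernel is degreewise finite. Culver and Zhang [CZ22] studied a homological variant, and [BMR+26] carries the two-tower method to coheight one. To our knowledge, (1.0.2) had not been decided for any $n\ge3$.

We prove the conjecture at all primes that are not smaller than the height.

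**Theorem A.** *If $n\le p$, then $H^*(\mathbb G_n,W)\to H^*(\mathbb G_n,A)$ is an isomorphism.*

The boundary case $n=p$ uses the finiteness theorem of [OAI26]. Nothing else in this paper depends on that preprint.

Some restriction on the height is necessary at every prime.

**Theorem B.** *Let $n=4$ if $p=2$, and let $n=p(p-1)$ if $p$ is odd. Then $H^*(\mathbb G_n,W)\to H^*(\mathbb G_n,A)$ is not surjective. In particular, the chromatic vanishing conjecture is false.*

Thus the least height $n_0(p)$ at which the conjecture fails satisfies $p<n_0(p)\le\max\{4,p(p-1)\}$. We do not determine $n_0(p)$, and the heights $n>p$ not listed in Theorem B remain open.

At large primes, Theorem A gives an integral form of the computation of $\mathbb Q\otimes\pi_*L_{K(n)}S^0$ in [BSSW24, Theorem A].

**Corollary C.** *Let $p$ be odd with $2p-2>n^2$. Then $\pi_{-s}L_{K(n)}S^0\cong H^s(\mathbb G_n,W)$ for $0\le s\le n^2$. If $p$ is sufficiently large with respect to $n$, then*

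$$\bigoplus_{s=0}^{n^2}\pi_{-s}L_{K(n)}S^0\cong\Lambda_{\mathbb Z_p}(\zeta_1,\dots,\zeta_n),\qquad|\zeta_i|=1-2i.$$

The idea of passing to the Drinfeld tower is due to [BSSW24]. There it is applied to the sheaf $\hat{\mathcal O}^+$, and the comparison with $A$ loses a power of $p$. We apply it to the tilted sheaf $\hat{\mathcal O}^{\flat+}$. The comparison then loses a power of a parameter $z$, and this loss can be repaired using Frobenius and the Galois action. The repair follows methods from Fontaine–Laffaille theory; see [LL23] for torsion bounds of this kind and [GLS14] for the Galois congruence we use.

For Theorem B we divide the stabilizer group by its center. At the stated heights, the quotient contains a group $(\mathbb Z/p)^2$ with a virtually abelian centralizer and a very non-reduced fixed scheme. A variant of Gross's quasi-canonical liftings [Gro86] detects this. Quillen's flag manifold argument [Qui71] then produces cohomology classes, much as in the theory of modules without cohomology for finite groups [BCR90].

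**Outline of the document.** Section 2 reduces the conjecture modulo $p$ and derives Corollary C. Section 3 states the results we use from arithmetic geometry. Section 4 compares the two towers modulo $p$, and Section 5 proves Theorem A. Section 6 proves Theorem B and relies only on Section 2.1.

## 2. Chromatic homotopy theory

### 2.1. The vanishing conjecture modulo $p$

We may assume $n\ge2$. Put $d=n-1$ and $R=A/p$, and let $\mathfrak m\subset R$ be the maximal ideal. Let $G=\operatorname{Aut}(\Gamma_n)=\mathcal O_D^\times$, where $D$ is the division algebra of invariant $1/n$ over $\mathbb Q_p$. We have $R=k\oplus\mathfrak m$ equivariantly.

Suppose that $L=\varprojlim L_a$ is the limit of a surjective tower of finite-dimensional representations of a compact $p$-adic analytic group $\Pi$. For a vector space $V$, put $L\hat\otimes V=\varprojlim L_a\otimes V$. The spaces $H^s(\Pi,L_a)$ are finite-dimensional [Laz65], so the Mittag-Leffler condition gives

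$$H^s(\Pi,L\hat\otimes V)=\varprojlim H^s(\Pi,L_a)\otimes V. \tag{2.1.1}$$

Hence $H^s(\Pi,L)\otimes V\to H^s(\Pi,L\hat\otimes V)$ is injective, and it is bijective if $H^s(\Pi,L)$ is finite-dimensional.

**Lemma 2.1.2.** *The map in (1.0.2) is an isomorphism if and only if $H^*(G,\mathfrak m)=0$.*

*Proof.* The cochain complex of $\mathbb G_n$ with values in $A/W$ is $p$-complete and $p$-torsion-free, and its reduction computes $H^*(\mathbb G_n,\mathfrak m)$. So (1.0.2) holds exactly when the latter vanishes. Galois descent gives $H^s(\mathbb G_n,\mathfrak m/\mathfrak m^a)\otimes_{\mathbb F_p}k\cong H^s(G,\mathfrak m/\mathfrak m^a)$. A tower of finite-dimensional spaces has zero limit exactly when it is pro-zero, and this condition is insensitive to extension of scalars. ∎

### 2.2. The proof of Corollary C assuming Theorem A

The hypothesis gives $p>n+1$. So the $E_2$-page of (1.0.1) vanishes unless $s\le n^2$ and $2p-2$ divides $t$. There is no room for differentials, and only $t=0$ contributes to the stems between $-n^2$ and $0$. This proves the first claim, compatibly with products.

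For $p$ large with respect to $n$, the ring $H^*(\mathbb G_n,k)$ is exterior over $\mathbb F_p$ on classes of degrees $1,3,\dots,2n-1$ [KS24], [DLH25]. Its dimension equals the rank of $H^*(\mathbb G_n,W)$ [BSSW24, Lemma 3.8.5]. The latter ring is therefore torsion-free, and it is exterior on lifts of these classes. ∎

## 3. Arithmetic prerequisites

### 3.1. Notation

Let $K=W[1/p]$ and $\Gamma_K=\operatorname{Gal}(\overline K/K)$, and let $C$ be the completion of $\overline K$. Let $\mathcal O^\flat$ be the tilt of $\mathcal O_C$, with fraction field $C^\flat$, and put $z=(p,p^{1/p},\dots)\in\mathcal O^\flat$. Thus $\mathcal O^\flat/z=\mathcal O_C/p$. For rational $a>0$, the symbol $z^a$ denotes any element whose valuation is $a$ times that of $z$.

A map of complexes of $\mathcal O^\flat$-modules is an *isogeny* if each cohomology group of its cone is killed by some power of $z$. It is an *almost isomorphism* if these groups are killed by $z^a$ for all $a>0$. Quotients of complexes are derived, and $\operatorname{Cts}(S,-)$ denotes continuous functions on a profinite set $S$.

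### 3.2. Prismatic cohomology

Let $\mathfrak S=W[\![z]\!]$ be the Breuil–Kisin prism, with $\phi(z)=z^p$ and distinguished element $\xi=z-p$. It maps to $A_{\inf}=W(\mathcal O^\flat)$ by $z\mapsto[z]$, and to the crystalline prism $W$ by $z\mapsto0$.

For a bounded prism $(\Lambda,\xi)$ and a $p$-complete $\Lambda/\xi$-algebra $B$, write $\Delta_{B/\Lambda}$ for derived prismatic cohomology and $\overline\Delta=\Delta/\xi$. We use the following facts from [BS22]. Cotangent complexes are $p$-completed.

* **(P1)** The formation of $\Delta$ commutes with completed base change of prisms. The $B$-algebra $\overline\Delta_{B/\Lambda}$ has an exhaustive conjugate filtration with graded pieces $\wedge^iL_{B/(\Lambda/\xi)}[-i]$. There is a natural equivalence $\operatorname{Fil}_1\simeq L_{B/\Lambda}[-1]$; see also [ALB23, Proposition 3.2.1].
* **(P2)** For a $k$-algebra $B$, the complex $\overline\Delta_{B/W}$ is the derived de Rham complex of $B/k$, up to a Frobenius twist of scalars. This identification respects Frobenius and the conjugate filtration.
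* **(P3)** Let $B$ be a completed filtered colimit of smooth $\mathcal O_C$-algebras of relative dimension at most $d$, and put $\Delta=\Delta_{B/A_{\inf}}$. For the linearized Frobenius $\varphi\colon\phi^*\Delta\to\Delta$, there is a natural map $\psi$ in the opposite direction such that both composites are $\xi^d$. The composite $\Delta\xrightarrow{\phi}\Delta\to\overline\Delta$ factors naturally through $B\to\overline\Delta$ [BS22, §15].
* **(P4)** Evaluation on perfectoid covers defines a natural map $\Delta_{B/A_{\inf}}\to R\Gamma(\operatorname{Spa}B[1/p],\mathbb A_{\inf})$. For smooth $B$, its Frobenius twist is induced by the canonical map $A\Omega=L\eta_\mu R\nu_*\mathbb A_{\inf}\to R\nu_*\mathbb A_{\inf}$ [BS22, Theorem 17.2].

For smooth or semistable formal schemes, this last map has kernel and cokernel killed by $\mu^i$ on the $i$th cohomology sheaf [BMS18, §6]. Modulo $p$, the element $\mu$ is a unit times $z^{p/(p-1)}$.

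### 3.3. The two towers

Let $\mathrm{LT}_K$ be the generic fiber of $\operatorname{Spf}A$. Let $\mathcal H$ be Drinfeld's symmetric space of dimension $d$, with its semistable model $\mathfrak H$, and put $J=\mathrm{GL}_n(\mathbb Z_p)$. Let $\mathrm{Sp}_i^*$ be the dual of the $i$th generalized Steinberg representation of $\mathrm{GL}_n(\mathbb Q_p)$ over $\mathbb F_p$. That representation is admissible.

* **(T1)** There is an isomorphism of stacks $[\mathrm{LT}_K/G]\cong[\mathcal H_K/J]$ over $K$; see [SW13] and [BSSW24, Theorem 3.9.1].
* **(T2)** $H^i_{\text{ét}}(\mathcal H_C,\mathbb F_p)\cong\mathrm{Sp}_i^*(-i)$, where Galois acts only through the Tate twist [CDN21, Theorem 1.1].
* **(T3)** $R\Gamma(\mathfrak H_{\mathbb F_p},\Omega^i_{\log})\simeq\mathrm{Sp}_i^*$, placed in degree zero [GK05], [CDN21].
* **(T4)** On $\mathfrak H_{\mathcal O_C}$, the complex $A\Omega$ is derived complete, and the cohomology sheaves of $A\Omega/(p,z^p)$ are Breuil–Kisin twists of the sheaves $\Omega^i_{\log}/p$ [ČK19, §4].

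The cohomology of a quotient stack $[X/\Pi]$ is the totalization of the cohomology of the Čech nerve $X\times\Pi^\bullet$. We write

$$P=R\Gamma([\mathrm{LT}_C/G],\hat{\mathcal O}^{\flat+})\simeq R\Gamma([\mathcal H_C/J],\hat{\mathcal O}^{\flat+}),$$

and $T^s$ for the $s$th étale cohomology group of the same stack with coefficients in $\mathbb F_p$.

### 3.4. Overview of the proof of Theorem A

We construct a complex $M$ of $k[\![z]\!]$-modules such that $M/z$ is the $G$-equivariant de Rham cohomology of $R$, and such that $M$ recovers $P$ after passing to $C^\flat$. The Drinfeld side shows that $T^s$ is a successive extension of characters of $\Gamma_K$. When $d\le p-1$, this forces Frobenius on $H^*(M/z)$ to take values in the constants. By the argument of Deligne–Illusie, the image of Frobenius is all of $H^*(G,R)$.

## 4. The cohomology of the two towers modulo $p$

### 4.1. Drinfeld's symmetric space

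**Proposition 4.1.1.** *For each $s$, the torsion submodule of $H^s(P)$ is killed by a power of $z$. The space $T^s$ is finite-dimensional, and $H^s(P)[1/z]\cong T^s\otimes C^\flat$ compatibly with $\phi$ and $\Gamma_K$. Every Jordan–Hölder factor of $T^s$ is a power of the cyclotomic character.*

*Proof.* Let $P'=\operatorname{Tot}R\Gamma(\mathfrak H_{\mathcal O_C}\times J^\bullet,A\Omega/p)$. Define $P_0'$ in the same way using a uniform open normal subgroup $J_0\subset J$. The bounds in Section 3.2 show that $P'\to P$ is an isogeny.

The scheme $\mathfrak H_{\mathbb F_p}$ is a locally finite union of projective varieties. Its coherent cohomology is therefore the limit of a tower with finite cohomology groups. So (T3) gives $R\Gamma(\mathfrak H_{\mathbb F_p},\Omega^i_{\log}\otimes V)\simeq\mathrm{Sp}_i^*\hat\otimes V$ for every $\mathbb F_p$-vector space $V$. By (T4), the complex $P_0'/z^p$ has a finite filtration with graded pieces

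$$R\Gamma(J_0,\mathrm{Sp}_i^*\hat\otimes\mathcal O^\flat/z^p)[-i].$$

The module $\mathrm{Sp}_i^*$ is finitely generated over the noetherian ring $\mathbb F_p[\![J_0]\!]$. Its total homology is finite, and by Poincaré duality so is its total cohomology. By (2.1.1), $P_0'/z^p$ is perfect over $\mathcal O^\flat/z^p$. Since $P'_0$ is complete, it is perfect over $\mathcal O^\flat$.

The ring $\mathcal O^\flat$ is coherent and $J/J_0$ is finite, so each $H^s(P')$ is finitely presented. Hence $H^s(P)$ has bounded torsion and finite rank.

For each $N\ge0$ there is an exact sequence of pro-étale sheaves

$$0\to\mathbb F_p\to z^{-N}\hat{\mathcal O}^{\flat+}\xrightarrow{\phi-1}z^{-pN}\hat{\mathcal O}^{\flat+}\to0.$$

Take cohomology and then the colimit over $N$. This identifies étale cohomology with the fiber of $\phi-1$ on $P[1/z]$. As $\phi$ is bijective on the finite-dimensional space $H^s(P)[1/z]$ and $C^\flat$ is algebraically closed, we obtain $H^s(P)[1/z]\cong T^s\otimes C^\flat$.

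Finally, exhaust $\mathcal H$ by quasi-compact $J$-stable opens. Their étale cohomology is computed by complexes of discrete $J$-modules, for which continuous cohomology agrees with $R\!\operatorname{Hom}_{\mathbb F_p[\![J]\!]}(\mathbb F_p,-)$. Passing to the limit gives a $\Gamma_K$-equivariant spectral sequence

$$\operatorname{Ext}^a_{\mathbb F_p[\![J]\!]}\big(\mathbb F_p,H^b_{\text{ét}}(\mathcal H_C,\mathbb F_p)\big)\Longrightarrow T^{a+b}.$$

The last claim now follows from (T2). ∎

### 4.2. Lubin–Tate space

Until the end of Section 5 we assume $d\le p-1$. Consider the cosimplicial rings

$$A^j=\operatorname{Cts}(G^j,A),\qquad R^j=A^j/p=\operatorname{Cts}(G^j,k)[\![u_1,\dots,u_d]\!].$$

Regard $A^j$ as a $p$-complete $W$-algebra, and put

$$M=\operatorname{Tot}\Delta_{A^\bullet/\mathfrak S}/p\in D(k[\![z]\!]).$$

**Lemma 4.2.1.** *The conjugate filtration on $\overline\Delta_{A^\bullet/\mathfrak S}/p$ has an $R^\bullet$-linear splitting. In particular,*

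$$M/z\simeq\bigoplus_{i=0}^dR\Gamma(G,\Omega^i_R)[-i].$$

*Proof.* This is the argument of Deligne–Illusie [DI87]. The ring $\operatorname{Cts}(G^j,k)$ is perfect, so $R^j$ is relatively perfect over $k[u_1,\dots,u_d]$. Thus $L_{A^j/W}$ is free on $du_1,\dots,du_d$.

The maps $W\to\mathfrak S\to W$ give a natural section of $L_{A^j/\mathfrak S}\to L_{A^j/W}$. By (P1), we obtain a natural map $\Omega^1_{R^j}[-1]\to\overline\Delta_{A^j/\mathfrak S}/p$ splitting the first step of the filtration. For $i\le d<p$, antisymmetrization followed by multiplication splits the $i$th step. ∎

For $m\ge1$, let $B_m=\mathcal O_C\langle u_1/p^{1/m},\dots,u_d/p^{1/m}\rangle$. The maximal ideal of $A$ maps into $p^{1/m}B_m$, so $G$ acts continuously on $B_m$. The corresponding closed balls exhaust $\mathrm{LT}_C$. Put $B_m^j=\operatorname{Cts}(G^j,B_m)$ and

$$Y=\operatorname{Tot}R\varprojlim_m\Delta_{B_m^\bullet/A_{\inf}}/p,\qquad M_C=M\hat\otimes_{k[\![z]\!]}\mathcal O^\flat.$$

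By (P1), $M_C$ is the totalization of $\Delta_{A^\bullet\hat\otimes\mathcal O_C/A_{\inf}}/p$. It therefore carries a semilinear action of $\Gamma_K$. We have maps

$$M_C\to Y\to P$$

compatible with $\phi$ and $\Gamma_K$. The second is an isogeny, because the bounds following (P4) are independent of $m$ and persist on adjoining profinite parameters. By (P3), $Y$ has a map $\psi$ with $\psi\varphi=z^d$ and $\varphi\psi=z^d$.

**Lemma 4.2.2.** *There is an almost isomorphism, compatible with conjugate filtrations,*

$$\bigoplus_{i=0}^dR\Gamma(G,\Omega_R^i\hat\otimes\mathcal O_C/p)[-i]\longrightarrow Y/z.$$

*Proof.* The ring $\hat R^j=\operatorname{Cts}(G^j,\mathcal O_C/p)[\![u_1,\dots,u_d]\!]$ maps compatibly to all $B_m^j/p$. Extending scalars in Lemma 4.2.1 from $R^\bullet$ to $\hat R^\bullet$ defines the map. It suffices to show that

$$\Omega^i_{R^j}\otimes_{R^j}\hat R^j\to R\varprojlim_m\Omega^i_{B_m^j}/p$$

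is an almost isomorphism.

The source is the product, over monomial forms $u^\alpha du_\beta$, of copies of $\operatorname{Cts}(G^j,\mathcal O_C/p)$. The $m$th term of the target is the direct sum of the modules

$$\operatorname{Cts}(G^j,\,p^{-w/m}\mathcal O_C/p^{1-w/m}\mathcal O_C),\qquad w=|\alpha|+|\beta|.$$

Each transition map kills all but finitely many summands, so we may replace sums by products in the limit. For a fixed monomial, the map to the $m$th term has kernel and cokernel killed by $p^{w/m}$. It becomes an almost isomorphism in the limit, and products of almost isomorphisms are almost isomorphisms. ∎

### 4.3. Finiteness

For $n=p$ only, we use the following statement.

**Theorem 4.3.1** ([OAI26, §1.2])**.** *For Morava $E$-theory over a sufficiently large finite field, the groups $H^s(G,\pi_0E_n/p)$ are finite for all $s$.*

By (2.1.1), it implies that $H^s(G,R)$ is finite-dimensional over $k$.

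**Proposition 4.3.2.** *All the spaces $H^s(G,\Omega^i_R)$ are finite-dimensional. Consequently each $H^s(M)$ is finitely generated over $k[\![z]\!]$, and $M_C\to Y$ is an almost isomorphism.*

*Proof.* For an $\mathcal O^\flat$-module $L$, let $\rho(L)$ be the supremum of the minimal numbers of generators of its finitely generated submodules. Since $\mathcal O^\flat$ is a valuation ring, $\rho$ does not increase on passing to submodules or quotients. It is subadditive in extensions, and $\rho(C^\flat)=1$.

Let $\tau^s$ be the torsion submodule of $H^s(Y)$. By Proposition 4.1.1, it is killed by a power of $z$, and $H^s(Y)$ has finite rank $r_s$. Applying $\psi$ and using that $\mathcal O^\flat$ is perfect, we see that for $t\in H^s(Y)$,

$$z^c\phi(t)=0\quad\Longrightarrow\quad z^{(c+d)/p}t=0. \tag{4.3.3}$$

If $z^c$ kills $\tau^s$, then so does $z^{(c+d)/p}$. Iterating, $z^c$ kills $\tau^s$ for every $c>d/(p-1)$.

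Put $b=1-1/(2p)$. We claim that $\rho(z^b\tau^s)<\infty$. If $d<p-1$, this module is zero. If $d=p-1$, consider the semilinear map

$$\tau^s\to H^s(Y/z),\qquad t\mapsto z^{1/4}\phi(t).$$

By (P3) and Lemma 4.2.2, its image lies in the image of $H^s(G,R\hat\otimes\mathcal O_C/p)$. That module is finitely generated by Theorem 4.3.1. If $t$ is in the kernel, then $z^{1/4}\phi(t)\in z\tau^s$, so $z^{1/2}\phi(t)=0$. Now (4.3.3) gives $z^bt=0$. Thus $z^b\tau^s$ is a quotient of a module with finite $\rho$, proving the claim.

Next let $\partial\colon H^s(Y/z)\to\tau^{s+1}$ be the boundary map, and suppose $z^b\partial x=0$. Then $\partial x$ is the boundary of a class in $H^s(Y/z^b)$. Let $x'$ be the image of that class under $z^{1-b}\colon Y/z^b\to Y/z$. We have $\partial x'=\partial x$ and $z^bx'=0$. So $z^bx=z^b(x-x')$ lies in the image of $z^bH^s(Y)$. Therefore

$$\rho\big(z^bH^s(Y/z)\big)\le\rho(z^b\tau^{s+1})+\rho(z^b\tau^s)+r_s<\infty.$$

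On the other hand, consider the map

$$\bigoplus_iH^{s-i}(G,\Omega^i_R)\otimes_k\mathcal O^\flat/z\to H^s(Y/z).$$

By Lemma 4.2.2 and (2.1.1), its kernel is almost zero. A free $\mathcal O^\flat/z$-module has no nonzero almost zero submodule, so the map is injective. As $b<1$, the preceding bound shows that its source has finite rank.

It follows that $H^s(M/z)$ is finite-dimensional. By derived completeness, $H^s(M)$ is finitely generated. By Lemma 4.2.2 and (2.1.1), the map $M_C\to Y$ is an almost isomorphism modulo $z$. By completeness it is an almost isomorphism. ∎

## 5. Proof of Theorem A

### 5.1. Removing the constants

By (P2), we may identify $H^s(M/z)$ with $H^s_{\mathrm{dR}}=H^s(G,\Omega_R^\bullet)$, up to a twist of scalars. Its Frobenius is the composite

$$H^s_{\mathrm{dR}}\xrightarrow{\ \mathrm{pr}\ }H^s(G,R)\xrightarrow{\ \iota\ }H^s_{\mathrm{dR}}, \tag{5.1.1}$$

where $\mathrm{pr}$ is the projection to $0$-forms and $\iota$ is induced by $f\mapsto f^p$.

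Lemma 4.2.1 shows that $\iota$ is injective, and that $H^s_{\mathrm{dR}}$ has the same dimension as $\bigoplus_iH^{s-i}(G,\Omega_R^i)$. These dimensions are finite, so the Hodge–de Rham spectral sequence degenerates. Hence $\mathrm{pr}$ is surjective.

The inclusion $W\subset A$ induces a map $R\Gamma(G,k)\otimes k[\![z]\!]\to M$. Let $\overline M$ be its cofiber. Then

$$H^s(\overline M/z)=H^s_{\mathrm{dR}}/\iota H^s(G,k).$$

Fix $g\in\Gamma_K$ with $g(p^{1/p})\ne p^{1/p}$, and put $\epsilon=g(z)/z$. Then $\epsilon-1$ is a unit times $z^{p/(p-1)}$.

**Proposition 5.1.2.** *Let $N=H^s(\overline M)$ and $N_C=N\otimes_{k[\![z]\!]}\mathcal O^\flat$.*

1. *The kernel and cokernel of $\varphi\colon\phi^*N\to N$ are killed by $z^d$.*
2. *The representation $(N_C[1/z])^{\phi=1}$ of $\Gamma_K$ is a successive extension of $\mathbb F_p$-valued characters.*
3. *Frobenius is nilpotent on $H^s(\overline M/z)$.*
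4. *$(g-1)N\subset(\epsilon-1)N_C$.*

*Proof.* (1) The map $\psi$ of (P3) is natural for $\mathcal O_C\to B_m$, so it passes to the cofiber $\overline Y$ of $R\Gamma(G,k)\otimes\mathcal O^\flat\to Y$. The map $N_C\to H^s(\overline Y)$ is an almost isomorphism. Finitely presented $\mathcal O^\flat$-modules have no nonzero almost zero submodules. Hence the claim holds for $N_C$, and by faithful flatness for $N$.

(2) By Propositions 4.1.1 and 4.3.2, this representation is an extension of a subrepresentation of the trivial module $H^{s+1}(G,\mathbb F_p)$ by a quotient of $T^s$.

(3) The composite $\mathrm{pr}\circ\iota$ is the Frobenius of $H^s(G,R)$, so it suffices to show that Frobenius is nilpotent on $H^s(G,\mathfrak m)$. Its $j$th iterate lands in the kernel of $H^s(G,\mathfrak m)\to H^s(G,\mathfrak m/\mathfrak m^{p^j})$. This kernel is zero for large $j$, by (2.1.1) and finite-dimensionality.

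(4) Let $w=[z]([\epsilon^{1/p}]-1)\in A_{\inf}$. The ideal $(w)$ is stable under $\phi$ and $g$. The element $w$ is nonzero both modulo $p$ and modulo $\xi$, so $p$ and $\xi$ are nonzerodivisors on $A_{\inf}/w$. Thus $(A_{\inf}/w,\xi)$ is a bounded prism.

Since $g[z]-[z]\in(w)$, the map $\mathfrak S\to A_{\inf}/w$ is unchanged by composition with $g$. By (P1), the map $\overline M\to(\overline M\hat\otimes\mathcal O^\flat)/w$ is also unchanged by composition with $g$. Hence $(g-1)N\subset wN_C$. Modulo $p$, the element $w$ is a unit times $\epsilon-1$. ∎

### 5.2. The vanishing of Frobenius

**Lemma 5.2.1.** *The module $N=H^s(\overline M)$ is free for every $s$.*

*Proof.* Suppose that $N_{\mathrm{tor}}$ has exponent $z^a$ with $a\ge1$. Then $\phi^*N_{\mathrm{tor}}$ has exponent $z^{pa}$, and $z^a\phi^*N_{\mathrm{tor}}\subset\ker\varphi$. Proposition 5.1.2(1) gives $pa\le a+d$. So $a=1$ and $d=p-1$.

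For $0\ne t\in N_{\mathrm{tor}}$, the element $1\otimes t\in\phi^*N$ then has exact order $z^p$, and so is not in $\ker\varphi$. Thus $\phi$ is injective on $N_{\mathrm{tor}}$. But $N_{\mathrm{tor}}$ embeds in $N/z\subset H^s(\overline M/z)$, where $\phi$ is nilpotent. This is a contradiction. ∎

**Proposition 5.2.2.** *Frobenius is zero on $H^s(\overline M/z)$.*

*Proof.* By Lemma 5.2.1, this group is $N/z$. Choose a full $\Gamma_K$-stable flag in $(N_C[1/z])^{\phi=1}$.

The subgroup of $\Gamma_K$ fixing $z$ is the absolute Galois group of $k(\!(z)\!)$, and it acts trivially on $N$. By Fontaine's equivalence between its representations and étale $\phi$-modules, the flag comes from a $\phi$-stable flag in $N[1/z]$. Intersecting with $N$, we find a basis $e_1,\dots,e_r$ in which both $\phi$ and $g$ are triangular. After rescaling by units,

$$\phi(e_j)\equiv z^{a_j}e_j\pmod{e_1,\dots,e_{j-1}}.$$

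Parts (1) and (3) of Proposition 5.1.2 give $1\le a_j\le d<p$.

The residue field of $\mathcal O^\flat$ is $k$. Using part (4), define

$$\Theta\colon N\to N_C\otimes_{\mathcal O^\flat}k=N/z,\qquad\Theta(x)=\frac{g(x)-x}{\epsilon-1}.$$

This map is $k$-linear and kills $zN$, so it is an endomorphism of $N/z$. Moreover

$$(g-1)\phi(x)=\phi((g-1)x)\in(\epsilon-1)^pN_C,$$

so $\Theta\circ\phi=0$.

The endomorphism $\Theta$ is triangular. Write the $j$th diagonal entry of $g$ as $c_j=1+\theta_j(\epsilon-1)$, with $\theta_j\in\mathcal O^\flat$. The relation $g\phi=\phi g$ gives $c_j^{p-1}=\epsilon^{a_j}$. Expanding to first order in $\epsilon-1$, the residue of $\theta_j$ is $-a_j$, which is nonzero in $k$. Thus $\Theta$ is invertible, and $\phi=0$ on $N/z$. ∎

### 5.3. Conclusion of the proof

*Proof of Theorem A.* By Proposition 5.2.2, the composite (5.1.1) has image in $\iota H^s(G,k)$. Since $\mathrm{pr}$ is surjective and $\iota$ is injective, $H^s(G,R)=H^s(G,k)$. Hence $H^*(G,\mathfrak m)=0$, and Lemma 2.1.2 applies. ∎

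## 6. Proof of Theorem B

Let $\mathfrak m^\vee=\varinjlim(\mathfrak m/\mathfrak m^a)^*$ be the continuous dual of $\mathfrak m$, a discrete $G$-module. The center $\mathbb Z_p^\times$ of $G$ acts trivially on $A$. Put $\overline G=G/\mathbb Z_p^\times$.

If a profinite group $\Pi$ acts on a compact manifold $X$ through a finite quotient and $V$ is a discrete $\Pi$-module, we write $H^*_\Pi(X;V)$ for Borel cohomology. It is the colimit of $H^*_{\Pi/U}(X;V^U)$ over small open normal subgroups $U$.

### 6.1. Modules without cohomology

**Lemma 6.1.1.** *If $H^*(G,\mathfrak m)=0$, then $H^*(\overline G,\mathfrak m^\vee)=0$.*

*Proof.* Choose a uniform open normal subgroup $U\subset G$, and embed $Q=G/U$ in a unitary group $X=U(r)$. Let $G$ act on $X$ by left translation. For a discrete $k[G]$-module $L$, there are spectral sequences converging to $H^*_G(X;L)$ with $E_2$-pages

$$H^a(G,L)\otimes H^b(X,k)\qquad\text{and}\qquad H^a(Q\backslash X;H^b(U,L)).$$

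In the first we have used that $X$ is connected, so that $G$ acts trivially on its cohomology.

The group $U$ satisfies Poincaré duality in dimension $n^2$ [Laz65]. The group $G$ acts trivially on $H^{n^2}(U,k)$, since its adjoint representation has determinant one. Also $Q\backslash X$ is a closed oriented manifold. So for finite-dimensional $L$, the second spectral sequence shows that cup product is a perfect pairing

$$H^s_G(X;L)\times H_G^{n^2+r^2-s}(X;L^*)\to k.$$

Take $L=\mathfrak m/\mathfrak m^a$ and vary $a$. All groups are finite-dimensional, so inverse limits are exact. The first spectral sequence and the hypothesis give $\varprojlim_aH^*_G(X;\mathfrak m/\mathfrak m^a)=0$. By duality, $H^*_G(X;\mathfrak m^\vee)=0$.

If $H^*(G,\mathfrak m^\vee)$ were nonzero, its lowest nonzero group would survive in the row $b=0$ of the first spectral sequence. Hence it vanishes. The same lowest-degree argument, applied to

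$$H^a(\overline G,\mathfrak m^\vee)\otimes H^b(\mathbb Z_p^\times,\mathbb F_p)\Longrightarrow H^{a+b}(G,\mathfrak m^\vee),$$

finishes the proof. ∎

**Lemma 6.1.2.** *Let $\Pi$ be a profinite group, $E\subset\Pi$ a finite abelian subgroup, and $\mathcal C$ the centralizer of $E$. Let $V$ be a discrete $k[\Pi]$-module with $H^*(\Pi,V)=0$. Then each class in $H^*(\mathcal C,V)$ is killed by the Euler class of some complex representation of $\mathcal C$ with no nonzero $E$-fixed vector.*

*Proof.* For an open normal subgroup $U\subset\Pi$, let $\mathcal C_U\subset\Pi$ be the preimage of the centralizer of $E$ in $\Pi/U$. These groups decrease to $\mathcal C$. So a given class in $H^*(\mathcal C,V)$ extends to a class $\gamma\in H^*(\mathcal C_U,V)$ for some $U$.

Embed $\Pi/U$ in $U(r)$, and let $L$ be the centralizer of $E$ in $U(r)$. Then $X=U(r)/L$ is a complex flag manifold. Its base point $o$ has stabilizer $\mathcal C_U$ in $\Pi$. The tangent space $T_oX=\mathfrak u(r)/\mathfrak u(r)^E$ has no nonzero $E$-fixed vector.

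The group $\Pi$ acts trivially on $H^*(X,k)$, so the Serre spectral sequence gives $H^*_\Pi(X;V)=0$. Now consider the Gysin map for the finite orbit $\Pi o$, followed by restriction to $o$:

$$H^*(\mathcal C_U,V)=H^*_\Pi(\Pi o;V)\to H_\Pi^{*+\dim_{\mathbb R}X}(X;V)\to H^{*+\dim_{\mathbb R}X}(\mathcal C_U,V).$$

This composite is multiplication by the Euler class of $T_oX$. It is zero, so that class kills $\gamma$. ∎

### 6.2. A fixed scheme in Lubin–Tate space

Let $n$ be as in Theorem B. Define $F=\mathbb Q_p(x_1,x_2)$ by the following table, in which $e$ is the ramification index of $F$ and $q$ is the order of its residue field.

| | $x_1$ | $x_2$ | $e$ | $q$ |
|---|---|---|---|---|
| $p$ odd | $\zeta_p$ | $(1+p)^{1/p}$ | $p(p-1)$ | $p$ |
| $p=2$ | $\sqrt{-1}$ | $\sqrt{-3}$ | $2$ | $4$ |

For odd $p$, the element $x_2-1$ satisfies an Eisenstein equation of degree $p$. So $F$ is the compositum of totally ramified extensions of coprime degrees $p-1$ and $p$. In both cases $[F:\mathbb Q_p]=n$ and $q^e=p^n$.

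Let $\pi$ be a uniformizer of $F$, and normalize the valuation by $v(p)=1$. For odd $p$, we have $x_1\equiv x_2\equiv1\pmod{\pi^2}$. For $p=2$, we have $x_2\equiv1\pmod{\pi^2}$, and $x_1-1$ is a uniformizer.

Let $\mathcal G$ be the Lubin–Tate formal $\mathcal O_F$-module with $[\pi](X)=\pi X+X^q$. It has height $n$, and we take $\Gamma_n=\mathcal G_k$. Then $F$ is a maximal subfield of $D$. In $\overline G$, consider the subgroups

$$T=\mathcal O_F^\times/\mathbb Z_p^\times,\qquad E=\langle x_1,x_2\rangle\cong(\mathbb Z/p)^2,\qquad E'=E\times T',$$

where $T'$ is the prime-to-$p$ part of $T$. Thus $|E'|=p^2(q-1)/(p-1)$.

**Proposition 6.2.1.** *The trivial module $k$ is a direct summand of the $k[E']$-module $\mathfrak m^\vee$.*

*Proof.* We construct two $E$-fixed points of Lubin–Tate space. The first, $P_0\colon A\to\mathcal O_{KF}$, classifies $\mathcal G$.

For the second, let $\alpha$ be a primitive $\pi^2$-torsion point of $\mathcal G$, and put $S=\mathbb Z_p[x_1,x_2]\alpha$. By the congruences above, $S$ has order $q$, and its elements killed by $\pi$ form a subgroup of index $p$. The quotient $\mathcal G'=\mathcal G/S$ is defined by the isogeny

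$$h(X)=\prod_{s\in S}(X+_{\mathcal G}s),$$

which reduces to $X^q$. So $\mathcal G'$ is again a deformation of $\Gamma_n$, and the automorphisms $x_1,x_2$ of $\Gamma_n$ lift to it. It defines an $E$-fixed point $P_1\colon A\to\mathcal O_C$.

A primitive $\pi^j$-torsion point of $\mathcal G$ has valuation $v_j=1/(eq^{j-1}(q-1))$. The $p$-torsion points of $\mathcal G'$ are the points $h(\beta)$ with $p\beta\in S$. There are two cases.

* If $\pi p\beta\ne0$, then every $\beta+_{\mathcal G}s$ is a primitive $\pi^{e+2}$-torsion point, and $v(h(\beta))=qv_{e+2}$. This case accounts for $p^n-p^{n-1}$ points of $\mathcal G'[p]$.
* Otherwise every $\beta+_{\mathcal G}s$ is killed by $\pi^{e+1}$, and $v(h(\beta))\ge qv_{e+1}>qv_{e+2}$.

Hence the Newton polygon of $[p]_{\mathcal G'}$ has a vertex at $p^{n-1}$. Its height is

$$(p^n-p^{n-1})\,q\,v_{e+2}=\frac{p-1}{pe(q-1)}. \tag{6.2.2}$$

Let $f\in A$ be the coefficient of $X^{p^{n-1}}$ in the $p$-series of the universal deformation. It lies in the maximal ideal. Put

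$$y=\prod_{t\in E'}t(f).$$

For $t\in G$, the value $P_1(t(f))$ is the corresponding coefficient for a formal group law isomorphic to $\mathcal G'$. So it has valuation (6.2.2). On the other hand, $P_0$ sends the maximal ideal of $A$ into $(\pi)$. Therefore

$$v(P_1(y))=\frac pe\le1,\qquad v(P_0(y))\ge\frac{|E'|}{e}>\frac pe. \tag{6.2.3}$$

Let $I\subset A$ be the ideal generated by all $t(a)-a$ with $t\in E$ and $a\in A$. Both $P_0$ and $P_1$ kill $I$. We claim that $y\notin pA+I$.

Suppose instead that $y\equiv pa\pmod I$. The first part of (6.2.3) forces $p/e=1$ and makes $P_1(a)$ a unit. Then $a$ is a unit of the local ring $A$, so $v(P_0(y))=1$. This contradicts the second part.

By Krull's intersection theorem, $y$ is nonzero in $R/(IR+\mathfrak m^c)$ for some $c$. This is a finite-dimensional $E'$-module on which $E$ acts trivially. Choose a functional $\lambda$ on it with $\lambda(y)=1$, and average over $T'$ to make $\lambda$ invariant under $E'$. Its restriction to $\mathfrak m$ gives an equivariant map $k\to\mathfrak m^\vee$. Evaluation at the invariant element $y\in\mathfrak m$ is an equivariant retraction. ∎

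### 6.3. Conclusion of the proof

*Proof of Theorem B.* The map in (1.0.2) is injective by [BSSW24, Theorem B]. Suppose it is also surjective, and put $V=\mathfrak m^\vee$. By Lemmas 2.1.2 and 6.1.1, $H^*(\overline G,V)=0$.

Let $\mathcal C$ be the centralizer of $E$ in $\overline G$. Let $\mathcal S\subset H^*(\mathcal C,k)$ be the multiplicative set of Euler classes of complex representations without nonzero $E$-fixed vectors. Lemma 6.1.2 says that

$$H^*(\mathcal C,V)[\mathcal S^{-1}]=0.$$

A lift of an element of $\mathcal C$ conjugates each $x_i$ to $\eta_ix_i$, where $\eta_i\in\mathbb Z_p^\times$ and $\eta_i^p=1$. The pair $(\eta_1,\eta_2)$ defines a homomorphism from $\mathcal C$ to a finite $p$-group. Its kernel is $T$, because $F$ is its own centralizer in $D$.

Let $T_0$ be the group of $p^j$th powers in the pro-$p$ part of $T$, with $j$ so large that $T_0\cong\mathbb Z_p^{n-1}$. Then $T_1=E'\times T_0$ is a normal subgroup of $\mathcal C$ of $p$-power index. So $k[\mathcal C/T_1]$ has a finite filtration by trivial modules. By Shapiro's lemma,

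$$H^*(T_1,V)[\mathcal S^{-1}]=0.$$

Let $k[b_1,b_2]\subset H^*(E,k)$ be the polynomial ring on the first Chern classes of a basis of characters of $E$. Each element of $\mathcal S$ restricts on $E$ to a product of nonzero linear forms in $b_1,b_2$. Since $H^*(T_1,k)=H^*(E,k)\otimes H^*(T_0,k)$ and the second factor is an exterior algebra, its restriction to $T_1$ is this product plus a nilpotent class. It follows that $H^*(T_1,V)$ is a torsion $k[b_1,b_2]$-module.

We now remove the factors of $T_0$ one at a time. Suppose that $H^*(\Pi\times\mathbb Z_p,V)$ is torsion, where $\Pi=E'\times\mathbb Z_p^i$. The Hochschild–Serre sequence shows that it surjects onto $H^*(\Pi,V)^{\mathbb Z_p}$, so these invariants are torsion. If $\sigma$ generates $\mathbb Z_p$, then $\sigma-1$ is a locally nilpotent $k[b_1,b_2]$-linear operator on $H^*(\Pi,V)$. By induction on the order of nilpotence, all of $H^*(\Pi,V)$ is torsion.

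We conclude that $H^*(E',V)$ is a torsion $k[b_1,b_2]$-module. But by Proposition 6.2.1 it contains $H^*(E',k)\supset k[b_1,b_2]$. This contradiction proves the theorem. ∎
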